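\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{maintheo}{Main result}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Mm}{\mathrm{M}_m}
\newcommand{\E}{\mathsf{E}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Jr}{J_{\mathrm{row}}}
\newcommand{\Jc}{J_{\mathrm{col}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
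\newcommand{\ten}{\otimes}
\newcommand{\dem}{\noindent {\bf Proof. }}
\newcommand{\demof}[1]{\noindent {\bf Proof of #1. }}
\newcommand{\fin}{\hspace*{\fill} $\square$ \vskip0.2cm}

\begin{document}

\title[Completely isometric embedding of $L_q$ into $L_p$]
{Completely isometric embedding of $L_q$ into $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

A noncommutative $L_p$ space carries more information than its norm. Matrices over it form again an $L_p$ space, and the resulting sequence of norms is its natural operator space structure \cite{P2}. Every classical embedding theorem for $L_p$ spaces therefore raises two questions: whether it survives with matrix coefficients, and whether it survives with the same constant. For the embedding of $L_q$ into $L_p$, $1 \le p<q \le 2$, Junge and Parcet \cite{JP,JP2} answered the first question. They found a completely isomorphic embedding of $L_q(\cM)$ into some $L_p(\cA)$, where $\cA$ inherits QWEP or hyperfiniteness from $\cM$. They left the second question as an open problem. We solve it here, and we show that the answer changes if $\cA$ is required to be hyperfinite.

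\begin{maintheo}
For $1 \le p<q \le 2$ and any von Neumann algebra $\cM$, the operator space $L_q(\cM)$ is completely isometric to a subspace of $L_p(\cA)$ for some von Neumann algebra $\cA$. In addition:
\begin{itemize}
\item[\textbf{(a)}] $\cA$ may be taken $\mathrm{QWEP}$ whenever $\cM$ is.
\item[\textbf{(b)}] Suppose $\cM$ is hyperfinite with separable predual, and let $\mathcal{R}_\infty$ be the hyperfinite $\mathrm{III}_1$ factor. For every $\varepsilon>0$ there is an embedding $\xi: L_q(\cM) \to L_p(\mathcal{R}_\infty)$ with $\|\xi\|_{cb}\|\xi^{-1}\|_{cb} \le 1+\varepsilon$.
\item[\textbf{(c)}] If $\dim \cM \ge 2$ and $\cN$ is hyperfinite, there is no completely isometric embedding of $L_q(\cM)$ into $L_p(\cN)$.
\end{itemize}
\end{maintheo}

Thus the best constant for hyperfinite targets is $1$, and it is not attained. Let us compare this with what was known. The commutative isometric embedding comes from $q$-stable variables and is due to Bretagnolle, Dacunha-Castelle and Krivine \cite{BDK}. Its noncommutative Banach space version was proved by Junge \cite{J0}; see Randrianantoanina \cite{Ran} and the recent paper of Huang, Junge, Sukochev and Zanin \cite{HJSZ} for type III algebras. The target algebras in these works are finite, and such targets cannot serve for operator spaces: Pisier \cite{P5} showed that the operator Hilbert space $\mathrm{OH}$ does not cb-embed into a semifinite predual. Complete isomorphisms into type III spaces were found by Junge \cite{J2} for $\mathrm{OH}$ and by Xu \cite{X3} for $C_q$ and $R_q$. Haagerup and Musat \cite{HM} embedded $\mathrm{OH}$ into $L_1(\mathcal{R}_\infty)$ with constant $\sqrt2$, and recorded as open whether $\mathrm{OH}$ is completely isometric to a subspace of a noncommutative $L_1$ space. The following special case of the main result answers their question when $q=2$.

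\begin{theoA}
Let $1<q \le 2$. There are a $\mathrm{QWEP}$ algebra $\cA$ and $x_1,x_2,\ldots \in L_1(\cA)$ such that, for all finite families of matrices $(a_k)$,
$$\Big\| \sum\nolimits_k a_k \ten x_k \Big\|_1 = \inf_{a_k=\alpha b_k \beta} \|\alpha\|_{2q'} \Big( \sum\nolimits_k \|b_k\|_q^q \Big)^{\frac1q} \|\beta\|_{2q'}.$$
\end{theoA}

Our argument treats the two factors $\alpha$ and $\beta$ separately, and so it proves more. For $x \in \Mm(L_q(\cM))$ and $0<r_1,r_2 \le \infty$, put
$$\|x\|_{(r_1,q,r_2)} = \inf \big\{ \|\alpha\|_{r_1} \|z\|_{L_q(\Mm(\cM))} \|\beta\|_{r_2} \, \big| \ x=\alpha z\beta, \ \alpha,\beta \in \Mm \big\}.$$

\begin{theoB}
Let $0<p<q \le 2$ and $1/p=1/r_1+1/q+1/r_2$. For every von Neumann algebra $\cM$ there are a von Neumann algebra $\cA$, which is $\mathrm{QWEP}$ if $\cM$ is, and a linear map $\xi: L_q(\cM) \to L_p(\cA)$ such that
$$\|(id \ten \xi)(x)\|_{L_p(\Mm(\cA))} = \|x\|_{(r_1,q,r_2)} \quad \mbox{for all $m \ge 1$ and $x \in \Mm(L_q(\cM))$}.$$
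If $\cM$ is hyperfinite with separable predual and $\varepsilon>0$, there is a map into $L_p(\mathcal{R}_\infty)$ for which this holds up to the factor $1+\varepsilon$.
\end{theoB}

Here is the idea when $r_1=r$, $r_2=\infty$ and $q<2$. An optimal factorization $x=\alpha z$ satisfies an Euler--Lagrange equation. We construct a random matrix $U$, indexed by a tree with a scaling symmetry, and take $\xi(x)$ to be essentially $h^{1/r} U x$, where $h$ is the density of a state. The variances of $U$ are chosen so that the Dyson equation for the resolvent of $\xi(x)\xi(x)^*$ becomes that Euler--Lagrange equation. In Haagerup's $L_p$ space a single resolvent determines the norm, and we obtain the constant $1+\varepsilon$ once the entries of $U$ are small. The symmetry group of the tree is solvable, so hyperfiniteness is preserved. An ultraproduct then removes $\varepsilon$. The next result shows that hyperfiniteness has to be lost in this last step.

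\begin{theoC}
If $1 \le p<q \le 2$ and the two-dimensional space $\ell_q^2$ embeds completely isometrically into $L_p(\cN)$, then $\cN$ is not hyperfinite.
\end{theoC}

Section \ref{S1} contains the Euler--Lagrange equation, and Section \ref{S2} the resolvent estimate. In Section \ref{S3} we construct the embedding and prove Theorem B. Theorem C is proved in Section \ref{S4}.

Several ideas are taken from elsewhere. The expansion in Section \ref{S2} is a variant of the non-backtracking expansions of random matrix theory, see Sodin \cite{So} and Erd\H{o}s--Knowles \cite{EK}. The link between matrix Dyson equations and minimization over positive matrices is used by Mai--Speicher \cite{MS} and Kargin \cite{Ka} to compute determinants of semicircular elements. The trace in Lemma \ref{core} is an instance of the mass transport principle \cite{BLPS}. In Section \ref{S4} we recover moments from matrix norms as de la Salle \cite{dlS} did for finite traces, and we use a splitting in the style of Haagerup--Pisier \cite{HP}. We note one limitation: (b) is proved for separable preduals only, whereas the isomorphic statement in \cite{JP} has no such restriction.

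\subsection*{Background and notation}

We use the words hyperfinite and injective interchangeably. We write $\widetilde{\cM}$ for the core $\cM \rtimes_\sigma \R$, with its trace $\tau$ and its dual action $\theta$, so that $\tau\theta_s=e^{-s}\tau$. Haagerup's space $L_p(\cM)$ consists of the $\tau$-measurable operators $x$ with $\theta_s(x)=e^{-s/p}x$, and $\|x\|_p^p=\tr |x|^p$, see \cite{Ta,Te}. We use the standard identity
\begin{equation} \label{distr}
\tau\big(b \, 1_{(s,\infty)}(|x|)\big) = s^{-p} \tr(b|x|^p) \qquad (x \in L_p(\cM), \ b \in \cM, \ s>0).
\end{equation}
In particular, convergence in $L_p(\cM)$ is the same as convergence in measure. Throughout the paper
$$f(t)=\frac{t}{1+t} \qquad \mbox{and} \qquad \kappa_p = p\int_0^\infty \frac{s^{1-p}}{1+s^2} \, ds \quad (0<p<2).$$
For $0<p<2$, \eqref{distr} gives
\begin{equation} \label{fnorm}
\tau\big(b f(xx^*)\big) = \kappa_p \tr(b|x^*|^p).
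\end{equation}
The norms of the tracial spaces $L_1(\tau)$ and $L_2(\tau)$ are written $\|\cdot\|_{1,\tau}$ and $\|\cdot\|_{2,\tau}$. Matrix algebras carry the unnormalized trace $\Tr$. Linear maps act entrywise on matrices, except that $\tau$ and $\tr$ mean $\Tr \ten \tau$ and $\Tr \ten \tr$. The $\Mm$-valued partial traces are $\tau'=id \ten \tau$ and $\tr'=id \ten \tr$.

In the definition of $\|x\|_{(r_1,q,r_2)}$ we may take $\alpha$ and $\beta$ invertible, by passing to $(\alpha\alpha^*+\varepsilon)^{1/2}$ and $(\beta^*\beta+\varepsilon)^{1/2}$. From \cite[Chapter 1]{P2} we need the following facts for $1 \le p<q$ and $1/r=1/p-1/q$. We have $S_p^m(L_p(\cA))=L_p(\Mm(\cA))$, and
\begin{equation} \label{pisier}
\|x\|_{S_p^m(L_q(\cM))} = \|x\|_{(2r,q,2r)}, \qquad \|\xi\|_{cb} = \sup\nolimits_m \|id_{S_p^m} \ten \xi\|
\end{equation}
for every linear map $\xi$ between operator spaces. Hence Theorem B gives the main result apart from (c). Part (c) follows from Theorem C, since two orthogonal nonzero projections in $\cM$ yield a completely isometric copy of $\ell_q^2$ in $L_q(\cM)$.

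\numberwithin{equation}{section}

\section{Optimal factorizations} \label{S1}

We start with two consequences of the resolvent identity.

\begin{lemma} \label{subadd}
If $A$ and $B$ are positive $\tau$-measurable operators, then
$$\|f(A+B)-f(A)\|_{1,\tau} \le \tau(f(B)).$$
\end{lemma}

\dem With $w=(1+A)^{-1/2}$ we have $f(A+B)-f(A)=wf(wBw)w \ge 0$. Its trace is at most $\tau(f(wBw))=\tau(f(B^{1/2}w^2B^{1/2})) \le \tau(f(B))$. \fin

\begin{lemma} \label{series}
Let $0<p<2$, $X \in L_p(\cM)$ and $b=b^* \in \cM$. For $|t|\,\|b\|<1$,
$$\frac{d}{dt} \big\|(1+tb)^{\frac12}X\big\|_p^p = \frac{p}{2\kappa_p} \sum_{n \ge 1} (-t)^{n-1} \tau\big( (bf(XX^*))^n \big).$$
In particular, the derivative at $0$ is $\frac p2 \tr(b|X^*|^p)$.
\end{lemma}

\dem Put $a=1+tb$, $w=(1+X^*X)^{-1/2}$ and $u=Xw$. Then $u$ is a contraction in $L_2(\tau)$ with $uu^*=f(XX^*)$, and
$$(1+X^*aX)^{-1} = w(1+tu^*bu)^{-1}w.$$
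So $f(X^*aX)-f(X^*X)=t\,wu^*buw+O(t^2)$ in $L_1(\tau)$. By \eqref{fnorm} and \eqref{distr}, the derivative of $\kappa_p\|a^{1/2}X\|_p^p$ at $0$ is
$$\tau\big(b XX^*(1+XX^*)^{-2}\big) = p\int_0^\infty \frac{s^{1-p}\,ds}{(1+s^2)^2} \ \tr(b|X^*|^p) = \frac p2 \, \tau\big(bf(XX^*)\big),$$
where we integrated by parts. For general $t$, apply this to $a^{1/2}X$ and $a^{-1}b$. The derivative is then
$$\frac p2 \, \tau\big(bX(1+X^*aX)^{-1}X^*\big) = \frac p2 \, \tau\big(bu(1+tu^*bu)^{-1}u^*\big),$$
and we expand the inverse in a Neumann series. \fin

\begin{lemma} \label{EL}
Let $0<p<q<2$ and $1/p=1/r+1/q$. Every $x \in \Mm(L_q(\cM))$ can be written $x=\alpha z$, with $\alpha \in \Mm$ positive and $z=\mathrm{supp}(\alpha) z$, so that
$$\alpha^r=\tr'(|z^*|^q) \qquad \mbox{and} \qquad \Tr \alpha^r = \|z\|_q^q = \|x\|_{(r,q,\infty)}^p.$$
\end{lemma}

\dem We may assume $x \ne 0$. By rescaling and the arithmetic-geometric mean inequality,
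\begin{equation} \label{amgm}
\|x\|_{(r,q,\infty)}^p = \inf_{x=\alpha z} \ \frac pr \|\alpha\|_r^r + \frac pq \|z\|_q^q.
\end{equation}
Let $e$ be the least projection in $\Mm$ with $ex=x$. Replacing $\alpha$ by $e\alpha$ and using the polar decomposition, we may restrict \eqref{amgm} to $\alpha$ positive and invertible in $e\Mm e$, with $z=\alpha^{-1}x$. By compactness, $\|ax\|_q \ge c\|a\|$ on $e\Mm e$ for some $c>0$. Hence $\alpha$ and $\alpha^{-1}$ stay bounded along a minimizing sequence, and the infimum is attained at some pair $(\alpha,z)$.

For self-adjoint $b \in e\Mm e$, insert the pair $\alpha(1+tb)^{-1/2}$, $(1+tb)^{1/2}z$ in \eqref{amgm} and differentiate at $t=0$. Lemma \ref{series} gives $\Tr(b\alpha^r)=\tr(b|z^*|^q)$. This is the first identity. The second follows by taking traces and using \eqref{amgm}. \fin

\section{A resolvent estimate} \label{S2}

Let $(\cV,\cE)$ be a countable simple graph, and let $\cE_K$ be sets of edges of bounded degree which increase to $\cE$. Let $(\cQ,\tau)$ be a semifinite algebra. Assume that for each finite $F \subset \cV$ we have a normal trace preserving conditional expectation $\E_F$ onto a subalgebra $\cQ_F$, and that
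\begin{equation} \label{indep}
\E_F\E_{F'}=\E_{F \cap F'}.
\end{equation}
We abbreviate $\E_{\{v\}}$ to $\E_v$. Let $G$ be either the free group or the free abelian group on $\cE$. Orient each edge. If it is oriented as $(v,w)$, let $\epsilon_{vw}$ be the corresponding generator in the group von Neumann algebra $L(G)$, and put $\epsilon_{wv}=\epsilon_{vw}^*$. We equip $\widehat{\cQ}=L(G) \bar\ten \cQ$ with the product trace and with the natural expectation $\E: \widehat{\cQ} \to \cQ$.

Fix $0<\eta,\delta \le 1$. Suppose that for adjacent $v,w$ we are given $B_{vw} \in \cQ_{\{v,w\}}$ with
\begin{equation} \label{hyp}
B_{wv}=-B_{vw}^*, \qquad \|B_{vw}\| \le \eta, \qquad \Delta_v := \sum\nolimits_w \E_v(B_{wv}^*B_{wv}) \le 1-\delta.
\end{equation}
Put $\Delta=\mathrm{diag}(\Delta_v)$. Let $S_K$ be the matrix with entries $\epsilon_{vw}B_{vw}$ for $\{v,w\} \in \cE_K$, and $0$ elsewhere. It is bounded and skew-adjoint. So
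$$R_K=(1-\Delta+S_K)^{-1} \in \widehat{\cQ} \bar\ten \mathcal{B}(\ell_2(\cV))$$
exists and has norm at most $1/\delta$.

\begin{proposition} \label{paths}
There is a constant $C_\delta$, depending only on $\delta$, such that for every vertex $o$ with $\sigma:=\tau(\Delta_o)<\infty$,
\begin{align*}
\limsup\nolimits_K \big\|1-(R_K)_{oo}\big\|_{2,\tau} & \le C_\delta \, \eta \sqrt{\sigma}, \\
\limsup\nolimits_K \big\|\E_o\E \big(1-(R_K)_{oo}\big)\big\|_{1,\tau} & \le C_\delta \, \eta \, \sigma.
\end{align*}
\end{proposition}

\dem By a \emph{path} of length $n \ge 0$ we mean a walk $\omega=(v_0,\ldots,v_n)$ with distinct vertices and $v_0=o$. A \emph{lasso} is such a path followed by one more step, to a vertex $v_i$ with $i \le n-2$. For a walk $\omega=(v_0,\ldots,v_n)$ of either kind, put $v(\omega)=v_n$ and
$$B_\omega=(-1)^nB_{v_nv_{n-1}} \cdots B_{v_1v_0}, \qquad \epsilon_\omega=\epsilon_{v_nv_{n-1}} \cdots \epsilon_{v_1v_0}.$$
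These walks use no edge twice, so $\epsilon_\omega$ determines the set of oriented edges of $\omega$. They leave each vertex at most once, so this set determines $\omega$. The unitaries $\epsilon_\omega$ are therefore orthonormal.

Let $\omega$ be a path ending at $v$, and let $u \notin \omega$ be a neighbour of $v$. Write $\E_\omega$ for the expectation attached to the vertex set of $\omega$, and put $b_u=B_{uv}^*B_{uv}$. By \eqref{indep} we have $\E_\omega b_u=\E_vb_u$, so that
$$\sum\nolimits_{u \notin \omega} \|B_{uv}B_\omega\|_{2,\tau}^2 \le \tau(B_\omega^*\Delta_vB_\omega).$$
Summing over the paths of length $n$ in the whole graph, we obtain by induction
\begin{equation} \label{decay}
\sigma_n := \sum\nolimits_{|\omega|=n} \|B_\omega\|_{2,\tau}^2 \le (1-\delta)^{n-1}\sigma \qquad (n \ge 1).
\end{equation}

Now fix $K$. Until further notice, all walks and neighbours are taken in $\cE_K$. Let $\mathcal{H}=\ell_2(\cV;L_2(\widehat{\cQ},\tau))$, let $(\e_v)$ be the basis of $\ell_2(\cV)$, and define the column
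$$\Psi=\sum\nolimits_{\mathrm{paths}} \epsilon_\omega B_\omega \, \e_{v(\omega)}.$$
By \eqref{decay}, the series for $\Psi-\e_o$, grouped by length, converges absolutely in $\mathcal{H}$. Also $\Psi_o=1$. Multiplication by $S_K$ adds one step to each path, and there are three possibilities.
\begin{itemize}
\item The step reaches a new vertex. These terms add up to $\e_o-\Psi$.
\item The step returns along the last edge of a path $(\omega,u)$. This gives the term $\epsilon_\omega b_uB_\omega \, \e_{v(\omega)}$.
\item The step produces a lasso.
\end{itemize}
Consequently $(1-\Delta+S_K)\Psi=\e_o+Z$, where
$$Z=\sum_{\mathrm{paths}} \epsilon_\omega m_\omega B_\omega \, \e_{v(\omega)} - \sum_{\mathrm{lassos}} \epsilon_\omega B_\omega \, \e_{v(\omega)}, \qquad m_\omega=\sum_{u \notin \omega} b_u-\Delta_{v(\omega)}.$$
All the terms in $Z$ are orthogonal. A path of length $n$ extends to at most $n$ lassos, so the second sum has squared norm at most $\eta^2\sum_n n\sigma_n$. For the first sum, put $v=v(\omega)$, let $\Delta_v^K$ be the part of $\Delta_v$ coming from $\cE_K$, and write
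$$m_\omega = \sum_{u \notin \omega} (b_u-\E_vb_u) - \sum_{u \in \omega} \E_vb_u - (\Delta_v-\Delta_v^K) = m_\omega'-m_\omega''-m_\omega'''.$$
For different $u \notin \omega$, the vectors $(b_u-\E_vb_u)B_\omega$ are orthogonal by \eqref{indep}. Moreover $\E_\omega((b_u-\E_vb_u)^2) \le \eta^2\E_vb_u$. Thus
$$\sum\nolimits_\omega \|m_\omega'B_\omega\|_{2,\tau}^2 \le \eta^2 \sum\nolimits_\omega \tau(B_\omega^*\Delta_{v(\omega)}B_\omega) \le \eta^2\Big(\sigma+\sum\nolimits_{n \ge 1}\sigma_n\Big).$$
Next, $\|m_\omega''\| \le |\omega|\eta^2$, so $\sum_\omega \|m_\omega''B_\omega\|_{2,\tau}^2 \le \eta^4\sum_{n \ge 1} n^2\sigma_n$. Finally, $\Delta_v^K$ increases to $\Delta_v$. Hence $\sum_\omega \|m_\omega'''B_\omega\|_{2,\tau}^2 \to 0$ as $K \to \infty$, by dominated convergence; we use \eqref{decay}, and $\sigma<\infty$ for the trivial path. Altogether
$$\limsup\nolimits_K \|Z\|_{\mathcal{H}} \le C_\delta \, \eta\sqrt\sigma.$$

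Taking the $o$-th coordinate in $\Psi=R_K\e_o+R_KZ$, we get $1-(R_K)_{oo}=(R_KZ)_o$. This proves the first estimate. For the second, we use $R_K=1+(\Delta-S_K)R_K$ to write
$$1-(R_K)_{oo} = Z_o+\sum\nolimits_w (\Delta-S_K)_{ow}(R_KZ)_w.$$
By the Cauchy--Schwarz inequality, the last sum has $L_1(\tau)$ norm at most $\sqrt{2\sigma} \, \delta^{-1}\|Z\|_{\mathcal{H}}$. The expectation $\E$ kills the lassos, so $\E_o\E Z_o=\Delta_o^K-\Delta_o$. This tends to $0$ in $L_1(\tau)$. \fin

\section{Construction of the embedding} \label{S3}

In the first two paragraphs of this section, $0<p<q<2$ and $1/p=1/r+1/q$. The algebra $\cM$ has a normal faithful state $\varphi$ with density $h \in L_1(\cM)$, and $N$ is a positive integer. By \eqref{distr} we have $\tau(F(h))=\int_0^\infty F(s)s^{-2}ds$.

\subsection{A scale invariant random matrix}

For $k \in \Z$, let $\cT_k$ be the set of cosets of $2^k\Z$ in the dyadic rationals $\Z[\frac12]$. Put $\cT=\bigcup_k \cT_k$, $|a|=2^{-k}$ for $a \in \cT_k$, and $|\emptyset|=0$. Two members of $\cT$ are nested or disjoint, and
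\begin{equation} \label{partition}
\sum\nolimits_{a \in \cT_k} |a \cap b|=|b| \qquad (b \in \cT, \ k \in \Z).
\end{equation}
The maps $\gamma(y)=2^{k(\gamma)}y+c$, with $k(\gamma) \in \Z$ and $c \in \Z[\frac12]$, form a solvable group $\Gamma$. It acts transitively on $\cT$, and $|\gamma a|=2^{-k(\gamma)}|a|$.

Let $\cV=\cT \times \{1,\ldots,2N\}$. We call $(a,i)$ a \emph{row} if $i \le N$ and a \emph{column} otherwise. For $v=(a,i)$ and $w=(b,j)$ we write $|v|=|a|$ and $|v \cap w|=|a \cap b|$. The edges are the pairs $(v,w)$, with $v$ a row and $w$ a column, such that $|v \cap w|>0$. Those with $2^{-K} \le |v|/|w| \le 2^K$ form $\cE_K$. The group $G$ is as in Section \ref{S2}. The abelian choice is used for Theorem B and the free one for Theorem C.

Consider the infinite tensor product
$$(\mathcal{P},\phi)=\bigotimes_{v \in \cV} \big( L_\infty[1,2] \bar\ten \cM, \, dt \ten \varphi \big),$$
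and let $t_v \in [1,2]$ be the coordinate in the $v$-th factor. Let $(\cQ,\tau_0,\theta)$ be the core of $\mathcal{P}$, and let $\cQ_F \subset \cQ$ be the core of the tensor product over $F$. The $\phi$-preserving expectations extend to $\tau_0$-preserving expectations $\E_F: \cQ \to \cQ_F$ which satisfy \eqref{indep}. We have $\cQ_{\{v\}}=L_\infty[1,2] \bar\ten \widetilde{\cM}$. Under each of these identifications $1 \ten h$ is the density of $\phi$. We again call it $h$; it generates $\cQ_\emptyset$.

The group $\Gamma$ permutes the tensor factors and the generators of $G$. This gives an action $\pi$ on $\widehat{\cQ}=L(G) \bar\ten \cQ$ which fixes $h$, preserves $\tau_0$ and commutes with $\theta$. Put $\beta_\gamma=\pi_\gamma\theta_{k(\gamma)\log 2}$ and define
$$\cC=\big\{ T \in \widehat{\cQ} \bar\ten \mathcal{B}(\ell_2(\cV)) \, \big| \ T_{\gamma v,\gamma w}=\beta_\gamma(T_{vw}) \mbox{ for all } \gamma,v,w \big\}.$$
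The flow $\theta$ acts entrywise on $\cC$. With $\mathcal{O}=\{\Z\} \times \{1,\ldots,2N\}$, set
$$\cA=\cC^\theta, \qquad \tau(T)=\frac{1}{N\log 2}\sum_{v \in \mathcal{O}} \tau_0(T_{vv}), \qquad \D(T)=\mathrm{diag}(\E T_{vv}).$$
Note that $\D$ is a $\tau$-preserving conditional expectation on $\cC$.

\begin{lemma} \label{core}
The algebra $\cA$ is $\sigma$-finite, and $(\cC,\tau,\theta)$ is its core. If $G$ is abelian, each of the following properties passes from $\cM$ to $\cA$: $\mathrm{QWEP}$, hyperfiniteness, and separability of the predual.
\end{lemma}

\dem The weight $\tau$ is normal, and it is faithful by transitivity. Given $T \in \cC$, let $F(a,b)=\sum_{i,j}\tau_0(|T_{(a,i),(b,j)}|^2)$. Then $F(\gamma a,\gamma b)=2^{-k(\gamma)}F(a,b)$. For $k \ge 0$ we get
$$\sum_{b \in \cT_k} F(\Z,b) = \sum_{y \in \Z[\frac12]/2^k\Z} F(\Z-y,2^k\Z) = 2^k\sum_{a \in \cT_0} F(a,2^k\Z) = \sum_{a \in \cT_{-k}} F(a,\Z).$$
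Exchanging the two variables shows that the outer terms also agree for $k<0$. Summing over $k$ gives $\tau(TT^*)=\tau(T^*T)$.

The nonsingular operator $H=\mathrm{diag}(|v|h)$ is affiliated with $\cC$, and $1_{(s,\infty)}(H)$ has finite trace for $s>0$. So $\tau$ is semifinite. Since $\theta_s(H^{it})=e^{-ist}H^{it}$, Landstad's characterization of dual actions \cite{La} identifies $\cC$ with the crossed product of $\cA$ by $\mathrm{Ad}\,H^{it}$, and $\theta$ with the dual action. Now $\cA$ is the fixed point algebra of $\Gamma$ in
$$\mathcal{B}=L(G) \bar\ten \mathcal{P} \bar\ten \mathcal{B}(\ell_2(\cV)).$$
It carries the normal faithful functional $\psi(T)=(N\log2)^{-1}\sum_{v \in \mathcal{O}} \phi(\E T_{vv})$. We have $\tau(H \,\cdot\,)=\psi \circ \int_\R \theta_s \, ds$, because the corresponding identity holds for $\tau_0(h\,\cdot\,)$ in each diagonal entry. Hence $\mathrm{Ad}\,H^{it}$ restricts to the modular group of $\psi$, and $\tau$ is the canonical trace.

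Let $G$ be abelian. Each of the three properties passes from $\cM$ to $\mathcal{B}$. An invariant mean on $\Gamma$ gives a norm one projection from $\mathcal{B}$ onto $\cA$, so they pass to $\cA$. For the permanence properties of QWEP, see \cite[Section 4]{Oz}. \fin

For $y \in \widetilde{\cM}$, let $j_v(y) \in \cQ_{\{v\}}$ be the function $t_v \mapsto \theta_{\log(t_v/|v|)}(y)$. Then $\beta_\gamma j_v=j_{\gamma v}$ and $j_v(h)=|v|h/t_v$. Let $\Jr(y)$ be the diagonal matrix with entries $j_v(y)$ on the rows and $0$ on the columns, and define $\Jc(y)$ in the opposite way. These are normal $*$-homomorphisms $\widetilde{\cM} \to \cC$ which commute with $\theta$. They preserve the trace, since $\int_1^2 dt/t=\log 2$. So they extend to measurable operators, and they map $L_s(\cM)$ into $L_s(\cA)$ for every $s$.

For a row $v$ and a column $w$, consider the central element of $\cQ$
$$u_{vw}=\Big( \frac{|v \cap w|}{N t_v |w|} \Big)^{\frac12} \le N^{-\frac12}.$$
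Let $U_K \in \cA$ have entries $\epsilon_{vw}u_{vw}$ for $(v,w) \in \cE_K$, with $v$ a row and $w$ a column, and $0$ elsewhere. The next lemma explains the choice of these variances.

\begin{lemma} \label{variance}
Let $F: \R_+ \to \Mm$ be positive, bounded and Borel, and let $y \in \Mm(\widetilde{\cM})$ be positive with finite trace. For every column $w$, and for every row $v$, respectively,
$$\sum_{v \ \mathrm{row}} \E_w\big(u_{vw}^2 \, j_v(F(h))\big)=\int_0^\infty F(s) \frac{ds}{s}, \qquad \sum_{w \ \mathrm{column}} \E_v\big(u_{vw}^2 \, j_w(y)\big)=\tau'(y) \ten j_v(h).$$
Both series are increasing limits of matrix-valued functions of commuting variables.
\end{lemma}

\dem In the first sum, $\E_w$ integrates out $t_v$. By \eqref{partition} the sum equals $\sum_k\int_1^2 F(h/2^kt) \, dt/t$, which is the stated integral.

For the second, let $\hat y(h)$ be the trace preserving expectation of $y$ onto the matrices over the algebra generated by $h$. This expectation commutes with $\theta$, so $\E_vj_w(y)=\int_1^2 \hat y(|w|h/t)\,dt$. By \eqref{partition} the sum equals
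$$\frac{|v|}{t_v} \sum_{k \in \Z} 2^k \int_1^2 \hat y\Big(\frac{h}{2^kt}\Big) dt = \frac{|v|}{t_v} \int_0^\infty \hat y\Big(\frac ht\Big) dt = \frac{|v|h}{t_v}\int_0^\infty \hat y(s) \frac{ds}{s^2}.$$
The last integral is $\tau'(y)$. \fin

\subsection{The one-sided embedding}

Put $c=r\int_0^\infty s(1+s^{r+2})^{-1}ds$ and $\lambda=(\kappa_q/c)^{1/r}$. We define linear maps $\xi_K: L_q(\cM) \to L_p(\cA)$ by
$$\xi_K(x)=\lambda c^{-\frac12} \, \Jr(h^{\frac1r}) \, U_K \, \Jc(x).$$
Given $x \in \Mm(L_q(\cM))$, we factorize $x=\alpha z$ as in Lemma \ref{EL} and set
\begin{equation} \label{data}
\rho=\lambda\alpha \ten h^{\frac1r}, \qquad g=(1+\rho^{r+2})^{-1}, \qquad \mu=\kappa_q\|x\|_{(r,q,\infty)}^p.
\end{equation}

\begin{theorem} \label{onesided}
The maps $\xi_K$ converge pointwise to a linear map $\xi: L_q(\cM) \to L_p(\cA)$. For each $\varepsilon>0$ there is $N_0=N_0(p,q,\varepsilon)$ with the following property. If $N \ge N_0$, $m \ge 1$, $x \in \Mm(L_q(\cM))$ and $X=\xi(x)$, then
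\begin{itemize}
\item[\textbf{(i)}] $\big| \kappa_p\|X\|_p^p-\mu \big| \le \varepsilon\mu$,
\item[\textbf{(ii)}] $\big\| \D f(XX^*)-\Jr(1-g) \big\|_{2,\tau}^2 \le \varepsilon\mu$.
\end{itemize}
\end{theorem}

\dem Put $X_K=\xi_K(x)$. We normalize $X_K$ on both sides so that Proposition \ref{paths} applies to it.

\vskip3pt

\noindent \emph{Step 1. Normalization.} Let $\ell=c^{-1/2}\rho g^{1/2}$. It is a matrix-valued function $\ell(h)$ which commutes with $\alpha$, and $\|\ell\| \le c^{-1/2}$. The choice of $c$ and $\lambda$ gives
\begin{equation} \label{ell}
\int_0^\infty \ell(s)^2\frac{ds}{s}=\mathrm{supp}(\alpha), \qquad \kappa_q (\alpha^r \ten h) \, \ell^2=1-g.
\end{equation}
Hence $\tau(f(\rho^{r+2}))=\tau(1-g)=\kappa_q\Tr\alpha^r=\mu$. Replacing $\alpha$ by a multiple in this computation, we find
\begin{equation} \label{reg}
\tau\big(f(\delta\rho^{r+2})\big)=\delta^{\frac{r}{r+2}}\mu \qquad (\delta>0).
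\end{equation}
Since $\alpha$ commutes with $U_K$, we also have
\begin{equation} \label{normal}
\Jr(g^{\frac12})X_K=\Jr(\ell)U_K\Jc(z).
\end{equation}
For $0<\Lambda \le \infty$, put
$$y=z(1+z^*z)^{-\frac12}1_{[0,\Lambda]}(|z|), \qquad \delta=\frac{q}{\kappa_q}\int_\Lambda^\infty \frac{s^{1-q}}{1+s^2}\,ds.$$
By \eqref{distr} and Lemma \ref{EL}, $\tau'(yy^*)=(1-\delta)\kappa_q\alpha^r$. For a row $v$ and a column $w$, define
$$B_{vw}=u_{vw}\,j_v(\ell)j_w(y), \qquad B_{wv}=-B_{vw}^*.$$
These elements have norm at most $\eta=(cN)^{-1/2}$. Lemma \ref{variance} and \eqref{ell} show that the operators $\Delta_v$ and $\Delta_w$ of \eqref{hyp} are
\begin{equation} \label{Delta}
\Delta_v=(1-\delta)\,j_v(1-g) \quad \mbox{for rows}, \qquad \Delta_w=j_w(y^*y) \quad \mbox{for columns}.
\end{equation}
Moreover $S_K=Y_K-Y_K^*$, where $Y_K=\Jr(\ell)U_K\Jc(y)$.

\vskip3pt

\noindent \emph{Step 2. Convergence.} Take $\Lambda=\infty$. By \eqref{Delta}, the series $\sum_w \tau_0(B_{vw}B_{vw}^*)$ converges for each row $v \in \mathcal{O}$. So $(Y_K)$ is Cauchy in $L_2(\tau)$. By \eqref{normal},
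$$X_K=\Jr(g^{-\frac12})\,Y_K\,\Jc\big((1+z^*z)^{\frac12}\big),$$
and the outer factors are fixed measurable operators. Thus $X_K$ converges in measure, hence in $L_p$, to an element $X$. By the resolvent identity, $f(X_KX_K^*) \to f(XX^*)$ in measure. This sequence is bounded in $L_1(\tau)$ and in operator norm, so it also converges in $L_2(\tau)$.

\vskip3pt

\noindent \emph{Step 3. Truncation.} From now on $\Lambda<\infty$, so $\delta>0$. Put $P=\Jc(1_{[0,\Lambda]}(|z|))$ and
$$W_K=\delta\Jr(\rho^{r+2})+X_KPX_K^*.$$
The positive operator $X_KX_K^*-X_KPX_K^*$ has a support of trace at most $\tau(1_{(\Lambda,\infty)}(|z|))=\Lambda^{-q}\mu/\kappa_q$. Two applications of Lemma \ref{subadd}, together with \eqref{reg}, give
\begin{equation} \label{trunc}
\big\|f(X_KX_K^*)-f(W_K)\big\|_{1,\tau} \le \varepsilon_\Lambda\mu, \qquad \varepsilon_\Lambda=\delta^{\frac r{r+2}}+\Lambda^{-q}/\kappa_q.
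\end{equation}
The difference is a contraction, so its squared $L_2(\tau)$ norm has the same bound. Note that $\varepsilon_\Lambda \to 0$ as $\Lambda \to \infty$.

\vskip3pt

\noindent \emph{Step 4. The resolvent.} Let $N \ge 1/c$. By \eqref{Delta}, condition \eqref{hyp} holds in $\Mm(\cQ)$ with $\min(\delta,(1+\Lambda^2)^{-1})$ in place of $\delta$. By the Schur complement formula, the row corner of $R_K$ is the inverse, in that corner, of
$$\Jr\big(g+\delta(1-g)\big)+Y_K\Jc\big((1-y^*y)^{-1}\big)Y_K^* = \Jr(g^{\frac12})(1+W_K)\Jr(g^{\frac12}).$$
Here we used \eqref{normal} and $y(1-y^*y)^{-1}y^*=z1_{[0,\Lambda]}(|z|)z^*$. Therefore, for every row $v$,
$$f(W_K)_{vv}=j_v(1-g)+j_v(g^{\frac12})\big(1-(R_K)_{vv}\big)j_v(g^{\frac12}),$$
while $f(W_K)$ vanishes on the columns. For the rows $v \in \mathcal{O}$ we have $\tau_0(\Delta_v) \le \mu\log 2$, and $j_v(g^{1/2})$ is a contraction in the range of $\E_v$. Proposition \ref{paths} now gives
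\begin{align*}
\limsup\nolimits_K \big|\tau(f(W_K))-\mu\big| & \le CN^{-\frac12}\mu, \\
\limsup\nolimits_K \big\|\D f(W_K)-\Jr(1-g)\big\|_{2,\tau}^2 & \le CN^{-1}\mu,
\end{align*}
where $C$ depends only on $p$, $q$ and $\Lambda$. We combine these estimates with \eqref{trunc}, \eqref{fnorm} and Step 2. Choosing first $\Lambda$ and then $N_0$ large enough, we obtain (i) and (ii). \fin

\subsection{Embedding for general von Neumann algebras}

It remains to treat the right factor, to include $q=2$, and to pass to the limit.

\vskip5pt

\demof{Theorem B} Let $F \subset L_q(\cM)$ be a separable closed subspace and let $\varepsilon>0$. We claim that there is a linear map $\xi_{F,\varepsilon}: F \to L_p(\cA_{F,\varepsilon})$ with
\begin{equation} \label{local}
\|x\|_{(r_1,q,r_2)} \le \|\xi_{F,\varepsilon}(x)\|_p \le (1+\varepsilon)\|x\|_{(r_1,q,r_2)} \qquad (m \ge 1, \ x \in \Mm(F)),
\end{equation}
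such that $\cA_{F,\varepsilon}$ inherits from $\cM$ each of the three properties in Lemma \ref{core}.

Suppose first that $r_2=\infty$. If $q<2$, choose a $\sigma$-finite projection $e$ with $F \subset L_q(e\cM e)$. A multiple of the map in Theorem \ref{onesided}, with $G$ abelian, satisfies \eqref{local}. If $q=2$, send an orthonormal basis $(\zeta_k)$ of $F$ to the matrix units $e_{1k} \in S_p$. For $x=\sum_k x_k \ten \zeta_k$, put $d=(\sum_k x_kx_k^*)^{1/2}$. The image of $x$ has norm
$$\|d\|_p=\inf\nolimits_\alpha \|\alpha\|_{r_1}\|\alpha^{-1}d\|_2=\inf\nolimits_\alpha \|\alpha\|_{r_1}\|\alpha^{-1}x\|_2=\|x\|_{(r_1,2,\infty)}.$$

The case $r_1=\infty$ follows by applying this to $F^*=\{x^* \, | \, x \in F\}$ and using the map $x \mapsto \xi(x^*)^*$. If $r_1$ and $r_2$ are both finite, let $1/s=1/r_1+1/q$. Take a map $\xi'$ from $F$ into an $L_s$ space for the indices $(r_1,q,\infty)$. Then take a map $\xi''$ from $\xi'(F)$ into an $L_p$ space for the indices $(\infty,s,r_2)$. Up to factors as close to $1$ as we wish,
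$$\|\xi''\xi'(x)\|_p \approx \inf_\beta \|\xi'(x\beta^{-1})\|_s\|\beta\|_{r_2} \approx \inf_{\alpha,\beta} \|\alpha\|_{r_1}\|\alpha^{-1}x\beta^{-1}\|_q\|\beta\|_{r_2}.$$
This proves the claim.

If $\cM$ is hyperfinite with separable predual, we take $F=L_q(\cM)$. The algebra $\cA=\cA_{F,\varepsilon}$ is hyperfinite with separable predual. By disintegration and the uniqueness of $\mathcal{R}_\infty$ \cite{Ha}, we have
$$\cA \subset \cA \bar\ten \mathcal{R}_\infty \simeq \mathcal{Z}(\cA) \bar\ten \mathcal{R}_\infty \subset \mathcal{R} \bar\ten \mathcal{R}_\infty \simeq \mathcal{R}_\infty,$$
where $\mathcal{Z}(\cA)$ is the center and $\mathcal{R}$ is the hyperfinite $\mathrm{II}_1$ factor. Both inclusions admit normal faithful conditional expectations. So $L_p(\cA)$ embeds into $L_p(\mathcal{R}_\infty)$ with all matrix norms preserved, and the last assertion of the theorem follows.

For arbitrary $\cM$, direct the pairs $(F,\varepsilon)$ by increasing $F$ and decreasing $\varepsilon$. Let $\mathcal{U}$ be an ultrafilter containing all the tails. Raynaud's theorem \cite{Ra} identifies, for $0<p<\infty$ and compatibly with matrix amplification,
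$$\prod\nolimits_{\mathcal{U}} L_p(\cA_{F,\varepsilon})=L_p(\cA), \qquad \mbox{where} \quad \cA=\Big(\prod\nolimits_{\mathcal{U}} (\cA_{F,\varepsilon})_*\Big)^*.$$
This algebra is QWEP if all the $\cA_{F,\varepsilon}$ are \cite{J5}. Each $x \in L_q(\cM)$ eventually belongs to $F$, so $\xi(x)=(\xi_{F,\varepsilon}(x))_{\mathcal{U}}$ defines a linear map. By \eqref{local} it satisfies the required identity. \fin

\begin{remark}
\emph{Let $1 \le p<2$ and $p \le s \le p'$. By Xu's formula \cite{X}, the norms of $S_p^m(C_s)$ and $S_p^m(R_s)$ have the form $\|\cdot\|_{(r_1,2,r_2)}$ with $1/r_1+1/r_2=1/p-1/2$. So Theorem B also shows that $C_s$ and $R_s$ embed completely isometrically into a noncommutative $L_p$ space. This sharpens the embeddings of these spaces in \cite{X3}.}
\end{remark}

\section{The obstruction to hyperfiniteness} \label{S4}

Theorem C will follow from its one-sided version. We write $\e_1,\e_2$ for the basis of $\ell_q^2=L_q(\C^2)$.

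\begin{theorem} \label{noninj}
Let $0<p<q<2$ and $1/p=1/r+1/q$. Suppose that $\eta_1,\eta_2 \in L_p(\cN)$ satisfy
$$\|b_1 \ten \eta_1+b_2 \ten \eta_2\|_p=\|b_1 \ten \e_1+b_2 \ten \e_2\|_{(r,q,\infty)}$$
for all matrices $b_1,b_2$. Then $\cN$ is not hyperfinite.
\end{theorem}

Multiply $\eta_1$ and $\eta_2$ by $(\kappa_q/\kappa_p)^{1/p}$. We compare them with the elements $\eta_{k,N}=\xi(\e_k)$ given by Theorem \ref{onesided} for $\cM=\C^2$, where $G$ is now the \emph{free} group. By part (i) of that theorem, the matrix norms of $(\eta_{1,N},\eta_{2,N})$ converge to those of $(\eta_1,\eta_2)$ as $N \to \infty$. Put
$$f_k=f(\eta_k\eta_k^*) \in \widetilde{\cN}, \qquad f_{k,N}=f(\eta_{k,N}\eta_{k,N}^*) \in \cC.$$
These are positive contractions whose traces are bounded uniformly in $N$. The algebras $\cQ$ and $\D(\cC)$ are now commutative.

\subsection{Moments and the free model}

We first show that the matrix norms determine the joint distribution of $f_1$ and $f_2$.

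\begin{lemma} \label{moments}
For all $n \ge 1$ and $k_1,\ldots,k_n \in \{1,2\}$,
$$\lim\nolimits_N \tau(f_{k_1,N} \cdots f_{k_n,N})=\tau(f_{k_1} \cdots f_{k_n}).$$
\end{lemma}

\dem Let $X=\mathrm{diag}(\eta_{k_1},\ldots,\eta_{k_n})$, and define $X_N$ in the same way. For a self-adjoint contraction $b \in \mathrm{M}_n$ and $-1<t<1$, we have
$$\|(1+tb)^{\frac12}X_N\|_p^p \to \|(1+tb)^{\frac12}X\|_p^p.$$
By Lemma \ref{series}, these functions are power series in $t$ with uniformly bounded coefficients. By Vitali's theorem the coefficients converge. In particular,
$$\tau\big((bf(X_NX_N^*))^n\big) \to \tau\big((bf(XX^*))^n\big).$$
Both sides are homogeneous polynomials of degree $n$ in $b$. By polarization, the convergence holds for every $b \in \mathrm{M}_n$. For the cyclic shift $b=e_{12}+\cdots+e_{n-1,n}+e_{n1}$, the two sides are $n$ times the moments in the statement. \fin

Next we show that rapidly oscillating functions of $f_{k,N}$ have a small diagonal. For $n \in \Z$ and $0 \le y \le 1$, let $\psi_n(y)=y^2(1-y)^2e^{iny}$.

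\begin{lemma} \label{diagonal}
There are numbers $\vartheta_n$, tending to $0$ as $|n| \to \infty$, and elements $d_{n,N} \in \D(\cC)$ with $\|d_{n,N}\| \le \vartheta_n$, such that for all $n$ and $k$
$$\lim\nolimits_N \|\D\psi_n(f_{k,N})-d_{n,N}\|_{2,\tau}=0.$$
\end{lemma}

\dem Take $m=1$ and $x=t^{1/2}\e_k$ with $t>0$. Then $\alpha^r=t^{p/2}$, and \eqref{data} gives
$$1-g=f\big((td)^\varsigma\big), \qquad \mbox{where} \quad d=(\lambda^rh)^{\frac2p} \quad \mbox{and} \quad \varsigma=\frac p2+\frac pr<1.$$
By Stieltjes inversion, $f(s^\varsigma)=\int_0^\infty f(su)\,d\nu(u)$ for the probability measure
$$d\nu(u)=\frac{\sin\pi\varsigma}{\pi} \, \frac{u^{\varsigma-1}\,du}{1+2u^\varsigma\cos\pi\varsigma+u^{2\varsigma}}.$$
For $\psi(y)=y\chi(y)$ with $\chi \in C[0,1]$, put $\Phi_\psi(s)=\int \psi(f(su))\,d\nu(u)$. We claim that
$$\lim\nolimits_N \big\|\D\psi(f_{k,N})-\Jr(\Phi_\psi(d))\big\|_{2,\tau}=0.$$
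If $\chi(y)=t/(1+(t-1)y)$, then $\psi(f(s))=f(ts)$ and the claim is Theorem \ref{onesided} (ii). These functions $\chi$ span a dense subspace of $C[0,1]$, as one sees by differentiating at $t=1$. Both terms have $L_2(\tau)$ norm at most $C\|\chi\|_\infty$, uniformly in $N$. So the claim holds for every $\chi$.

It remains to check that $\vartheta_n=\sup_{s>0}|\Phi_{\psi_n}(s)|$ tends to $0$. We have $\Phi_{\psi_n}(s)=\int_0^1 e^{iny}k_s(y)\,dy$, where $k_s$ is $y^2(1-y)^2$ times the density of the image of $\nu$ under $u \mapsto f(su)$. The map $s \mapsto k_s \in L_1[0,1]$ is continuous, and it tends to $0$ as $s \to 0$ and as $s \to \infty$. Its range is therefore relatively compact, and the Riemann--Lebesgue lemma holds uniformly on it. \fin

The freeness of $G$ is used only in the following lemma. We represent $\cC$ in $\cQ \bar\ten \mathcal{B}(\ell_2(G \times \cV))$. There $\D$ becomes the projection onto the diagonal.

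\begin{lemma} \label{forest}
There is a diagonal projection $\Pi \in \cQ \bar\ten \mathcal{B}(\ell_2(G \times \cV))$ such that
$$\Pi\,\psi(f_{1,N})\,\Pi=\Pi\,\D\psi(f_{1,N}), \qquad \Pi^\perp\psi(f_{2,N})\,\Pi^\perp=\Pi^\perp\,\D\psi(f_{2,N})$$
for every $\psi \in C[0,1]$ with $\psi(0)=0$.
\end{lemma}

\dem For each edge $(v,w)$ and each $\gamma \in G$, join $(\gamma,w)$ to $(\epsilon_{vw}\gamma,v)$. A non-backtracking walk in the resulting graph spells a reduced word, so this graph is a forest. The matrices $U_K$ are supported on its edges. Choose a root in each tree.

We regard $\cQ$ as an algebra of functions on a measure space, and work at a point of that space. The copy of $\C^2$ at a column $w$ gives all the vertices $(\gamma,w)$ a colour, $1$ or $2$. The diagonal operator $\Jc(\e_k)$ is supported on the columns of colour $k$. Consider the matrices whose entries vanish unless the two indices are joined by a path on which every column has colour $k$. They form a weakly closed $*$-algebra. It contains $f(\xi_K(\e_k)\xi_K(\e_k)^*)$ for all $K$. By Step 2 in the proof of Theorem \ref{onesided} it contains $f_{k,N}$, and hence $\psi(f_{k,N})$. Moreover, $\psi(f_{k,N})$ is supported on the rows.

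Let $\Pi$ be the projection onto the rows which have a parent of colour $2$. On the path between two distinct rows of a tree, at least one endpoint is followed by its parent. If both rows belong to $\Pi$, the path thus contains a column of colour $2$. If neither does, it contains a column of colour $1$. So the off-diagonal entries of both compressions vanish. \fin

\subsection{Proof of the obstruction}

We use the following consequence of Connes' theorem, see \cite[Sections 3.8 and 9.3]{BO}. If a semifinite algebra is injective, then it is semidiscrete, and for all finite families $(z_j)$ in it and all $y \in L_2(\tau)$
\begin{equation} \label{semidiscrete}
\Big\|\sum\nolimits_j z_jyz_j^*\Big\|_{2,\tau} \le \Big\|\sum\nolimits_j z_j \ten \bar z_j\Big\|_{\min} \|y\|_{2,\tau}.
\end{equation}

\demof{Theorem \ref{noninj}} Fix $L \ge 1$. Choose $n \ge 1$ such that $\vartheta_{n'} \le 1/(2L)$ whenever $|n'| \ge n$. For $1 \le j \le L$, let $\chi_j(y)=y(1-y)e^{ijny}$ and
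$$a_j=\chi_j(f_{1,N}), \qquad b_j=\chi_j(f_{2,N}), \qquad z_j=\chi_j(f_1)\chi_j(f_2) \in \widetilde{\cN}.$$
Then $a_j^*a_l=\psi_{(l-j)n}(f_{1,N})$ and $b_jb_l^*=\psi_{(j-l)n}(f_{2,N})$. Let $Q_N \in \D(\cC)$ be the largest projection on which $|\D(a_j^*a_l)|$ and $|\D(b_jb_l^*)|$ are at most $1/L$ for all $j \ne l$. By Lemma \ref{diagonal} and Chebyshev's inequality, $\tau(1-Q_N) \to 0$. Consider
$$T_N=\sum_{j=1}^L a_jQ_Nb_j \ten \bar z_j = \sum_{j=1}^L (a_jQ_N\Pi \ten 1)(b_j \ten \bar z_j)+\sum_{j=1}^L (a_j \ten \bar z_j)(\Pi^\perp Q_Nb_j \ten 1).$$
By Lemma \ref{forest}, the row $(a_jQ_N\Pi)_j$ has Gram matrix $(\Pi Q_N\D(a_j^*a_l))_{j,l}$, whose norm is at most $2$. The column $(b_j \ten \bar z_j)_j$ has norm at most $\sqrt L$. So the first sum on the right has norm at most $\sqrt{2L}$. The second sum is treated in the same way, and we conclude that $\|T_N\|^2 \le 8L$.

Let $T=\sum_j z_j \ten \bar z_j$. Each $\chi_j(y)/y$ is a uniform limit of polynomials, the traces of the $f_{k,N}$ are bounded, and $\tau(1-Q_N) \to 0$. Hence Lemma \ref{moments} shows that the $*$-moments of $(a_jQ_Nb_j)_j$ converge to those of $(z_j)_j$. For the product traces and every $l \ge 1$, this gives
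$$\tau\big((T^*T)^l\big)=\lim\nolimits_N \tau\big((T_N^*T_N)^l\big) \le (8L)^{l-1}\tau(T^*T)<\infty.$$
The product trace is faithful, so $\|T\|_{\min} \le \sqrt{8L}$.

Suppose that $\cN$ is hyperfinite. Then so is $\widetilde{\cN}$. Put $\chi(y)=y^3(1-y)^2$. We apply \eqref{semidiscrete} with $y=f_2$ and pair the result with $f_1$, to get
$$L\,\tau\big(\chi(f_1)\chi(f_2)\big)=\sum_{j=1}^L \tau(f_1z_jf_2z_j^*) \le \sqrt{8L}\,\|f_1\|_{2,\tau}\|f_2\|_{2,\tau}.$$
Since $L$ is arbitrary, $\tau(\chi(f_1)\chi(f_2))=0$. The support of $\chi(f_k)$ is the left support of $\eta_k$, so these two supports are orthogonal. It follows that the row matrix $(\eta_1 \ \eta_2)$ has norm $2^{1/p}\|\eta_1\|_p$. On the other hand, the factorization with $\alpha=e_{11}$ shows that its norm is at most $2^{1/q}\|\eta_1\|_p$. This contradicts $p<q$. \fin

\demof{Theorem C} Let $\zeta_1,\zeta_2 \in L_p(\cN)$ be the images of the basis of $\ell_q^2$. Put $1/r=1/p-1/q$ and $1/s=1/q+1/2r$. Then $p<s<2$ and $1/p=1/2r+1/s$. We shall apply Theorem \ref{noninj}, with indices $(2r,s)$ in place of $(r,q)$, to $\eta_k=e_{1k} \ten \zeta_k \in L_p(\mathrm{M}_2(\cN))$. By \eqref{pisier}, it suffices to show that for $b_1,b_2 \in \Mm$
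$$\Big\|\sum\nolimits_k e_{1k} \ten b_k \ten \e_k\Big\|_{(2r,q,2r)}=\Big\|\sum\nolimits_k b_k \ten \e_k\Big\|_{(2r,s,\infty)}.$$

Given a factorization $b_k=\alpha y_k$, write $y_k=y_k'\beta_k$ with $\|y_k'\|_q^q=\|\beta_k\|_{2r}^{2r}=\|y_k\|_s^s$. Then
$$e_{1k} \ten b_k=(e_{11} \ten \alpha)(e_{1k} \ten y_k')\,\mathrm{diag}(\beta_1,\beta_2),$$
which proves the inequality $\le$.

Conversely, let $e_{1k} \ten b_k=\alpha y_k\beta$ in $\mathrm{M}_{2m}$. Let $\alpha_1$ be the first block row of $\alpha$, with polar decomposition $\alpha_1=|\alpha_1^*|w$. Let $\beta_k$ be the $k$-th block column of $\beta$. Then $b_k=|\alpha_1^*|\,wy_k\beta_k$ and $\|\alpha_1\|_{2r} \le \|\alpha\|_{2r}$. The matrices $\beta_k^*\beta_k$ are the diagonal blocks of $\beta^*\beta$. Since $r \ge 1$, we have $\sum_k\|\beta_k\|_{2r}^{2r} \le \|\beta\|_{2r}^{2r}$. H\"older's inequality gives
$$\Big(\sum\nolimits_k \|wy_k\beta_k\|_s^s\Big)^{\frac1s} \le \Big(\sum\nolimits_k \|y_k\|_q^q\Big)^{\frac1q}\|\beta\|_{2r},$$
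which proves the inequality $\ge$. Thus $\mathrm{M}_2(\cN)$ is not hyperfinite, and neither is $\cN$. \fin

\end{document}
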